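# Rigorous bounds on critical slowing down of worm algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove upper bounds on the autocorrelation time $\tau$ of worm algorithms for the Ising, *XY*, $|\psi|^4$ and Gaussian models, at any coupling and on any graph of bounded degree. Up to logarithms, $\tau$ for the original algorithm is at most the susceptibility. An attraction between the two ends of the worm, which leaves every update local, reduces the bound to the bubble diagram. At the critical point this gives polylogarithmic $\tau$ in dimensions $d\ge4$, and a dynamical exponent $z\le1$ in $d=3$. For the Gaussian model we find the exponent of the original algorithm exactly: $z=1$ in $d=3$ and $z=0$ in $d\ge4$.

---

Local Monte Carlo schemes are usually slow at a continuous transition. Their autocorrelation time, counted in sweeps, grows with the system size as $\tau\sim L^z$, and for single-spin dynamics of the Ising model $z\ge2$ is a theorem [1]. Prokof'ev and Svistunov [2] found that the worm algorithm (WA) appears to escape this behavior. Their data for the Ising, *XY* and Gaussian models fit $\tau\sim\ln L$. Later simulations [3] confirmed the efficiency of WA for the Ising model, and it was noted there that a Li–Sokal [4] lower bound applies.

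Proven upper bounds are far weaker. For the Ising model on a bounded-degree graph with $n$ sites, Collevecchio, Garoni, Hyndman and Tokarev [5] bounded the relaxation time of the worm by $O(n^4)$ sweeps, which gives $z\le4d$. Feng, Guo and Zhang [6] recently proved that the related random-cluster dynamics mixes in $O(n\ln n)$ sweeps, which gives $z\le d$. We know of no bound on WA for the *XY* or $|\psi|^4$ model.

In this Letter we prove that a local Metropolis scheme can remove power-law slowing down in these models. Let $G$ be the two-point function, and put

$$\chi=\max_u\sum_vG(u,v),\qquad B=\max_u\sum_vG(u,v)^2 .$$

We show that the original WA has $\tau\le C\chi\ln^2n$. A "tethered" WA, whose weights include an attraction between the ends of the worm, has $\tau\le CB\ln^2n$. For the Ising model with two-state bonds, both bounds hold for the inverse spectral gap, without the logarithms. For the Gaussian model the original WA already has $\tau$ of order $B$ up to logarithms, so the Li–Sokal bound gives its exact exponent.

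Several ingredients are borrowed. Weights that depend on the end points were used in Refs. [7,8], with the opposite aim of favoring rare separations. Exchanging lines between two copies of a system is classical [9], and positive decompositions into pairings appear in Refs. [10]. The loop-by-loop comparison of two copies, the random starting point on each loop, and the exchange of an open path alone are used in recent work on the permanent [11]; see also [6]. The new steps are to derive the pairings from the Lee–Yang property, to match the weight of the ends to $G$ with no loss from path lengths, and to treat the Gaussian case sharply.

We first define the algorithm and state the general bound. We then derive a two-copy identity and apply it to closed and to open paths. After that we evaluate the bound at critical points, and finally we solve the Gaussian case.

Consider a connected graph with $n\ge2$ sites and degrees at most $\Delta$. The Gibbs weight is

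$$\exp\Big(\beta\sum_{\langle xy\rangle}X_{xy}\Big)\prod_x dq(\psi_x),\qquad \beta>0,$$

where $X_{xy}=\psi_x\psi_y$ for a real field and $X_{xy}=\psi_x\psi_y^*+\mathrm{c.c.}$ for a complex one. The probability measure $q$ is invariant under changes of sign or phase. We write $Q(k)=\int|\psi|^kdq$ and scale the field so that $Q(2)=1$. Log-convexity of moments then gives $Q(k+2)\ge Q(k)$.

Let $F(h)=\int e^{h\psi}dq$ in the real case and $F(h)=\int e^{h\psi^*+h^*\psi}dq$ in the complex case. We assume the Lee–Yang form

$$F(h)=e^{a|h|^2}\prod_j\big(1+\lambda_j|h|^2\big),\qquad a,\lambda_j\ge0,\quad \sum_j\lambda_j<\infty . \tag{1}$$

It holds for the Ising model ($F=\cosh h$), the *XY* model ($F=I_0(2|h|)$) and the Gaussian model. It also holds for real or complex $dq\propto e^{\mu|\psi|^2-U|\psi|^4}d\psi$ with $U>0$. In that case $F$ is an entire function of $|h|^2$ of order less than one with only negative zeros [12], and Hadamard's theorem applies.

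The high-temperature expansion places $N_b$ lines on each bond $b$. For complex fields, bonds and lines are directed, and a line $x\to y$ has an out-end at $x$ and an in-end at $y$. A site is balanced if its number of ends $k_x$ is even (real case), or if its in-ends and out-ends are equal in number (complex case). Closed-path (CP) configurations have all sites balanced and have probabilities

$$W(N)=\frac1Z\prod_b\frac{\beta^{N_b}}{N_b!}\prod_xQ(k_x). \tag{2}$$

A worm state $s=(N;u,v)$ has two extra ends: the tail, an in-end at $u$, and the head, an out-end at $v$. Its weight $W(s)$ is given by Eq. (2) with these ends counted. Thus $\sum_NW(N;u,v)=G(u,v)=\langle\psi_u\psi_v^*\rangle$, and $G(u,u)\ge1$.

We sample the distribution

$$\pi(N;u,v)=\rho(u,v)W(N;u,v)/S,\qquad S=\sum_{u,v}\rho(u,v)G(u,v).$$

The tether $\rho$ is any symmetric function with

$$G\le C_0\rho,\qquad \frac1{C_0n}\le\rho\le C_0,\qquad \rho(u,v)\le C_0\,\rho(u,v')\ \text{ for }v'\sim v. \tag{3}$$

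In particular $S\ge n/C_0$. The original WA has $\rho\equiv1$.

The updates are those of Ref. [2]. A "shift" takes $s=(N;u,x)$ to $s^y=(N+xy;u,y)$ by drawing a line to a neighbor $y$, or goes back by erasing that line. A "move" relocates coinciding ends. Each shift is proposed with probability at least $p$, each move with probability at least $p/n$, and acceptance follows the Metropolis–Hastings rule. The tether only multiplies the acceptance ratio by a ratio of two values of $\rho$.

Below, $C$ and $c$ denote positive constants that depend only on $\Delta$, $p$, $C_0$, and upper and lower bounds on $\beta$.

We define $\tau$ for an observable $O$ by writing the asymptotic variance of its estimate after $t$ steps as $2n\tau\,\mathrm{Var}(O)/t$. The observable may be a function of $s$ recorded at every step. It may also be a CP quantity, distributed according to $W$ and recorded when $u=v$. We require only that its kurtosis be at most $n^{C_0}$. The general result is

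$$\boxed{\ \tau\le C\,\frac{\Theta}{n}\,\ln^2n,\qquad \Theta=n\sigma+K^2,\ } \tag{4}$$

where

$$\sigma=\max_u\sum_v\rho(u,v)G(u,v),\qquad K=\max_{u,y}\frac{\sum_v\rho(u,v)G(y,v)}{\rho(u,y)} .$$

We obtain Eq. (4) from a variance inequality. Let $P$ be the transition matrix, let $J(s,s')=\pi(s)P(s,s')$, and let

$$\mathcal E(f)=\sum_{\{s,s'\}}J(s,s')\,[f(s)-f(s')]^2$$

be the Dirichlet form. Let $k(s)$ be the number of ends at the site of the head, extra ends included, and put $\omega=k(s)+k(s')$. We write $\mathcal E_\omega$ for the same sum with an additional factor $\omega^2$. We also set

$$\bar f(N)=\frac1n\sum_uf(N;u,u),\qquad \varepsilon(N,u)=f(N;u,u)-\bar f(N),\qquad \nabla_yf(s)=f(s^y)-f(s).$$

The inequality to be proved, for all bounded $f$, is

$$\mathcal V(f)\equiv\mathrm{Var}_\pi f+\mathrm{Var}_W\bar f\le C\,\Theta\,\mathcal E_\omega(f). \tag{5}$$

The dynamics enters in only two places. Equation (2) gives $W(s^y)\ge\beta W(s)/k(s^y)$, so for shifts

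$$\rho(u,y)W(s)\le CS\,\omega\,J(s,s^y). \tag{6}$$

For moves, $J\ge cW(N)/(nS)$. Since $\varepsilon(N,u)^2\le n^{-1}\sum_{u'}[f(N;u,u)-f(N;u',u')]^2$, this gives

$$\sum_{N,u}W(N)\,[k_u(N)+2]\,\varepsilon(N,u)^2\le CS\,\mathcal E_\omega(f). \tag{7}$$

We now take two copies of the system, red and blue. Fix a set of ends at one site and color them. Let $Q_rQ_b$ be the product of the two site factors, taken as zero if either color is unbalanced. It is obtained from $F(h_r)F(h_b)$ by differentiating once for each end and setting the fields to zero. With $R=|h_r|^2+|h_b|^2$ and $H=h_rh_b$, Eq. (1) gives

$$F(h_r)F(h_b)=e^{aR}\prod_j\big(1+\lambda_jR+\lambda_j^2HH^*\big).$$

This is a series in $R$, $H$ and $H^*$ with nonnegative coefficients. In a surviving term, each of these quadratic factors receives exactly two derivatives. A factor $R$ accepts two ends of equal color, with the same weight for red and blue. A factor $H$ or $H^*$ accepts two ends of opposite colors, in either order. Therefore

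$$Q_rQ_b=\sum_{\mathcal P}w(\mathcal P)\,\mathbf 1[\text{the coloring obeys }\mathcal P]. \tag{8}$$

Here a pairing $\mathcal P$ divides the ends into pairs labeled "equal" or "opposite", and $w(\mathcal P)\ge0$ *does not depend on the coloring*. For complex fields, an equal pair joins an in-end to an out-end, and an opposite pair joins two ends of the same type.

A diagram consists of an ordered list of $m$ lines, possibly some extra ends, a pairing at every site, and a coloring of the lines and extra ends that obeys the pairings. Its weight is $Z^{-2}(\beta^m/m!)\prod_xw(\mathcal P_x)$. By Eq. (8), summing at fixed red and blue configurations gives the product of their weights $W$. We use three properties of diagrams.

(i) The pairings link the lines into loops, and into open chains that join extra ends. Exchanging the colors along any loop or chain preserves the weight.

(ii) The red worm can perform this exchange one line at a time, drawing the blue lines and erasing the red ones. For complex fields it must follow blue arrows and oppose red ones. The rule for types stated after Eq. (8) makes this a consistent direction along the whole loop or chain.

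(iii) Summing over the position of a marked line in the list turns $\beta^m/m!$ into $\beta\cdot\beta^{m-1}/(m-1)!$. A marked line therefore contributes a factor $\beta$, and its ends act as extra ends. This remains true if the line is *cut*, meaning that its two ends are given different colors.

As a first application we bound the occupation numbers. Place $2j$ extra red ends at $x$, and exchange colors on the chain that starts at the first of them. This gives $\langle|\psi_x|^{2j}\rangle\le(2j-1)\,G(x,x)\,\langle|\psi_x|^{2j-2}\rangle$, a Gaussian inequality of Newman's type [13]. Since $G\le C_0^2$, it follows that $\langle e^{c|\psi_x|^2}\rangle\le2$. By Hölder's inequality there is a constant $\zeta>1$ such that

$$\sum_NW(N;u,v)\,\zeta^{k_x(N)}=\Big\langle\psi_u\psi_v^*\,e^{(\zeta-1)\beta\sum_{y\sim x}X_{xy}}\Big\rangle\le C, \tag{9}$$

and likewise $\langle\zeta^{k_x}\rangle_W\le C$. Taking $x=v$ and summing over $u,v$ gives $\langle\zeta^{k(s)}\rangle_\pi\le Cn$.

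Next we bound the variance over closed paths. Let the red and blue configurations $N,N'$ both be closed. At fixed lines and pairings, the allowed colorings form a hypercube with one coordinate per loop and uniform weight. Reversing all coordinates interchanges $N$ and $N'$. Let $N^\Gamma$ be the red configuration after an exchange on the loop $\Gamma$. The Poincaré inequality of the hypercube gives

$$2\,\mathrm{Var}_W\bar f=\big\langle[\bar f(N)-\bar f(N')]^2\big\rangle\le4\big\langle\mathrm{Var}_{\rm cube}\bar f\big\rangle\le\Big\langle\sum_\Gamma[\bar f(N^\Gamma)-\bar f(N)]^2\Big\rangle. \tag{10}$$

Orient $\Gamma$ as in (ii), or arbitrarily for real fields, and mark one of its lines $e$. Let the worm go around $\Gamma$, treating $e$ first if it is red and last if it is blue. This gives states $s_0=(N;u,u),\dots,s_{|\Gamma|}=(N^\Gamma;u,u)$, where $u$ is an end point of $e$. Apply the Cauchy–Schwarz inequality along this sequence and average over $e$. The length $|\Gamma|$ cancels, and

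$$[\bar f(N^\Gamma)-\bar f(N)]^2\le3\sum_{e\in\Gamma}\Big\{\sum_{j}[f(s_j)-f(s_{j-1})]^2+\varepsilon(N,u)^2+\varepsilon(N^\Gamma,u)^2\Big\}. \tag{11}$$

In the last two terms we may sum over both end points of $e$. By (i), each then contributes $\langle\sum_u[k_u(N)+k_u(N')]\,\varepsilon(N,u)^2\rangle$ to the average over diagrams. This is at most $CS\mathcal E_\omega$, by Eqs. (7) and (9) and the independence of $N$ and $N'$.

Consider now a step that treats a line $e'\ne e$. Exchange the colors of all pairs of ends met on the way from the middle of $e$ to the middle of $e'$. The result is a diagram of the same weight in which $e$ and $e'$ are cut. The red end of $e$ is at $u$ and serves as the tail, and its blue end is at some $u'\sim u$. The red end of $e'$ is at some $x$ and serves as the head, and its blue end is at some $y\sim x$.

The red part is thus a worm state $s$, and the step in question is the transition $\{s,s^y\}$. The blue part has extra ends at $y$ and $u'$, so its weights sum to $G(y,u')$. A cut diagram arises at most twice, since the original is recovered by exchanging colors on one of the two arcs between the cuts.

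For the step that treats $e$ itself, use whichever of the two colorings of $\Gamma$ has $e$ red. The two ends of $e$ are then the tail and head of a state $s$, and the transition is $\{s,s^u\}$. The blue part is closed, so its weights sum to one.

By (iii), the squared steps in Eq. (11) therefore have total average at most

$$2\beta\sum_{s=(N;u,x)}\ \sum_{y\sim x}\Big[\delta_{yu}+\beta\sum_{u'\sim u}G(y,u')\Big]W(s)\,[\nabla_yf(s)]^2 . \tag{12}$$

This expression is the reason for the tether: a shift is needed only in proportion to the correlation between the two ends. By Eq. (3) the bracket is at most $C\rho(u,y)$, and Eq. (6) yields

$$\mathrm{Var}_W\bar f\le CS\,\mathcal E_\omega(f). \tag{13}$$

We turn to open paths. Here the Cauchy–Schwarz inequality would cost a factor of the path length. We avoid this cost by working with first powers, as in the proof of Cheeger's inequality.

Let the red copy have tail $u$ and head $v$, let the blue copy be closed, and let the worm follow the chain from its head to its tail. By (i), it arrives at $(N;u,u)$ with total weight $G(u,v)W(N)$. For each step, exchange colors from the head up to the middle of the line being treated. This map is injective and cuts that line. The red part is a state $s=(N;u,x)$, the step is $\{s,s^y\}$, and the blue part has extra ends at $y$ and $v$. Hence, for any $\varphi\ge0$,

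$$\sum_NW(N;u,v)\,\varphi(N;u,v)\le G(u,v)\sum_NW(N)\,\varphi(N;u,u)+\beta\sum_{N,\,x\sim y}G(y,v)\,W(s)\,|\nabla_y\varphi(s)|.$$

Take $\varphi=(f-\langle\bar f\rangle_W)^2$, multiply by $\rho(u,v)/S$, and sum over $u$ and $v$. By Eq. (7), the first term on the right is at most $(n\sigma/S)\mathrm{Var}_W\bar f+C\sigma\mathcal E_\omega$. By Eq. (6), the second is at most

$$CK\sum_{s,y}J\,\omega\,|\nabla_yf|\,\Big(\sqrt{\varphi(s)}+\sqrt{\varphi(s^y)}\Big)\le CK\sqrt{\mathcal E_\omega(f)\,\langle\varphi\rangle_\pi}.$$

Solving for $\langle\varphi\rangle_\pi$, which is at least $\mathrm{Var}_\pi f$, we find

$$\mathrm{Var}_\pi f\le C\Big[\frac{n\sigma}{S}\,\mathrm{Var}_W\bar f+(\sigma+K^2)\,\mathcal E_\omega(f)\Big]. \tag{14}$$

Since $S\le n\sigma$, Eqs. (13) and (14) prove Eq. (5).

It remains to remove the factor $\omega^2$. Split $\mathcal E_\omega$ at $\omega=r$. For the part with $\omega>r$, use the Cauchy–Schwarz inequality and $\langle\zeta^{k(s)}\rangle_\pi\le Cn$. The result is a weak Poincaré inequality in the sense of Ref. [14],

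$$\mathcal V(f)\le C\Theta\,\big[r^2\mathcal E(f)+ne^{-cr}\|f\|_4^2\big],\qquad r\ge1. \tag{15}$$

By truncation it holds for all $f\in L^4(\pi)$.

Normalize $O$ to zero mean and unit variance. To leading order, the error of its estimate is the time average of a function $f$. If $O$ is recorded at every step, $f=O$. For a CP quantity the extra ends must be reweighted away, and

$$f=\frac Sn\,\delta_{uv}\,\frac{Q(k_u)}{\rho(u,u)\,Q(k_u+2)}\,O(N),$$

so that $\langle fg\rangle_\pi=\mathrm{Cov}_W(O,\bar g)$ for every $g$. In both cases $\langle fg\rangle_\pi^2\le\mathcal V(g)$ and

$$n\tau=\langle f(1-P)^{-1}f\rangle_\pi-\tfrac12\langle f^2\rangle_\pi . \tag{16}$$

Both $\|f\|_4$ and $\Theta$ are bounded by powers of $n$.

For $0<\lambda\le1$ put $g=(\lambda+1-P)^{-1}f$ and $A(\lambda)=\langle fg\rangle_\pi$. Then $\mathcal E(g)\le A$, $\ \|g\|_4\le\|f\|_4/\lambda$, and $-A'=\mathrm{Var}_\pi g$. Choosing $r=C\ln(n/\lambda)$ in Eq. (15) gives

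$$\max(A^2,-A')\le\mathcal V(g)\le TA+1,\qquad T(\lambda)=C\Theta\ln^2(n/\lambda)\ge1.$$

Thus $A\le T+1$ and $-\frac{d}{d\lambda}\ln(A+1)\le T$. The integral of $T$ from $0$ to $\lambda_0=1/(n\Theta)$ is bounded by a constant. Hence $A(0)\le C[A(\lambda_0)+1]\le C\Theta\ln^2n$, which proves Eq. (4).

The energy estimator $\mathcal N=\sum_bN_b$ satisfies the kurtosis condition. Its fourth moment is polynomial in $n$ by Eq. (9). Adding a two-line loop on a fixed bond shows that $\mathrm{Prob}(\mathcal N=j+2)\ge\beta^2(j+2)^{-2}\,\mathrm{Prob}(\mathcal N=j)$, so its variance is at least an inverse power of $n$.

Equilibration is polynomial as well. If the chain idles with probability $1/2$, iterating Eq. (15) gives

$$\mathrm{Var}_\pi P^tf\le e^{-ct/(\Theta r^2)}\,\mathrm{Var}_\pi f+C\Theta ne^{-cr}\|f\|_4^2 .$$

An empty state has probability at least $e^{-Cn}$, because convexity in $\beta$ gives $\ln Z\le\langle\mathcal N\rangle_W\le Cn$. Taking $f$ to be its normalized indicator and $r=Cn$, we see that $O(\Theta n^3)$ steps suffice from an empty start.

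The Ising model also has a version of WA with $N_b=0,1$ and bond weight $\tanh\beta$ [2]. For it the logarithms are absent. Apply Eq. (5), with uniformly proposed moves, to functions of the end points and the parities of the $N_b$. Given these data, the $N_b$ are independent and have bounded moments. The sum of $J\omega^2$ over the transitions between two parity classes is then at most $C$ times the smaller of their probabilities, with a further factor $1/n$ for moves. So $\mathcal E_\omega$ is at most $C$ times the Dirichlet form of the two-state algorithm. The spectral gap of that algorithm is therefore at least $c/\Theta$.

We now evaluate $\Theta$. The choice $\rho\equiv1$ is allowed whenever $G$ is bounded. This is automatic for the Ising and *XY* models. For $U>0$, integration by parts at the site where $G(x,x)$ is largest gives $G(x,x)^2\le C'[1+G(x,x)]$, with $C'$ depending only on $\Delta$ and the couplings. With $\rho\equiv1$ we have $\sigma=K=\chi\le Cn$, and so

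$$\tau\le C\chi\ln^2n\qquad\text{(original WA)}. \tag{17}$$

For the two-state Ising worm at fixed $\beta$, the relaxation time is $O(\chi)$ sweeps. This is at most $O(n)$, in place of the $O(n^4)$ of Ref. [5].

To choose a tether, let $\bar G$ be any function that obeys the conditions (3), and set

$$\rho=\bar G+(\bar B/n)^{1/2},\qquad \bar B=\max_u\sum_v\bar G(u,v)^2 . \tag{18}$$

Then $\sum_v\rho(u,v)^2\le4\bar B$, and the Cauchy–Schwarz inequality gives $\sum_v\rho(u,v)G(y,v)\le C\bar B$ for all $u,y$. Hence $\sigma\le C\bar B$ and $K^2\le Cn\bar B$, and

$$\tau\le C\bar B\ln^2n\qquad\text{(tethered WA)}. \tag{19}$$

If $G$ is bounded, a choice with $\bar B\le16B$ exists on every graph. It is the matrix product $\bar G=MGM$, where $M(u,v)=(2\Delta)^{-\mathrm{dist}(u,v)}$ has row sums at most $2$.

At a critical point the tether can be written down without knowing $G$. Take a box of side $L$ in $d\ge3$ with free boundaries, and $\beta\le\beta_c$. For the Ising, *XY*, and real or complex $|\psi|^4$ models,

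$$G(u,v)\le C\,(1+|u-v|)^{2-d}.$$

This is the infrared bound in position space [15], carried over to finite boxes by the Griffiths–Ginibre inequality [16]. We may therefore use $\bar G=(1+|u-v|)^{2-d}$, for which $\bar B$ is of order

$$b_d(L)=L\ \ (d=3),\qquad \ln L\ \ (d=4),\qquad 1\ \ (d\ge5). \tag{20}$$

For the 2D Ising model we may use $\bar G=(1+|u-v|)^{-1/4}$ [17]. Table I lists the resulting bounds. On a periodic lattice with even $L$ and $d\ge3$, the infrared bound and Parseval's identity give $B\le\chi^2/n+Cb_d(L)$ at any temperature.

| Model at $\beta_c$ | Original WA | Tethered WA |
|---|---|---|
| Ising, $d=2$ | $L^{7/4}$ | $L^{3/2}$ |
| Ising, *XY*, $\lvert\psi\rvert^4$, $d=3$ | $L^2$ | $L$ |
| Ising, *XY*, $\lvert\psi\rvert^4$, $d=4$ | $L^2$ | $\ln L$ |
| Ising, *XY*, $\lvert\psi\rvert^4$, $d\ge5$ | $L^2$ | $1$ |

*Table I. Upper bounds on $\tau$ in sweeps, for free boundaries. Each entry is multiplied by $C\ln^2L$, or by $C$ alone for the two-state Ising algorithm.*

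Finally we consider the Gaussian model on a periodic lattice, with $G(u,u)\le C_0$. We claim that for large $n$ the energy autocorrelation time of the *original* WA satisfies

$$cB\le\tau\le CB\ln^2n, \tag{21}$$

and that the upper bound holds for every observable allowed in Eq. (4). The gain over Eq. (17) arises because one excursion of the head refreshes loops at many sites, as in a lamplighter walk [18].

We use the loop gas of Ref. [19]. Let $\theta=1$ for complex fields and $\theta=1/2$ for real ones. Then $G(u,v)=\sum_{\gamma:u\to v}\beta^{|\gamma|}$ is a sum over walks. Also $\ln Z=\sum_\ell m(\ell)$ is a sum over rooted closed walks, with $m(\ell)=\theta\beta^{|\ell|}/|\ell|$. Give each bond its own coupling and compare coefficients. This shows that $W(N)$ is the law of the line numbers of a Poisson gas $\mathcal L$ of loops with intensities $m(\ell)$, and that

$$W(N;u,v)=\sum_{\gamma:u\to v}\beta^{|\gamma|}\,W(N-\gamma). \tag{22}$$

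In particular $W(s^y)\ge\beta W(s)$, and $S=n\chi$.

For a function $\Phi$ of the gas, let $\|\Phi\|$ be its $L^2$ norm and let $D_\ell\Phi=\Phi(\mathcal L+\ell)-\Phi(\mathcal L)$. In the basis of products of Charlier polynomials, the operators $\sqrt{m(\ell)}\,D_\ell$ are independent Bose annihilation operators. Let $\hat n$ be their total number operator, and define the seminorms $|\Phi|_\ell=\|(1+\hat n)^{-1/2}D_\ell\Phi\|$. Then

$$|\Phi|_\ell\le\|D_\ell\Phi\|,\qquad \sum_\ell m(\ell)\,|\Phi|_\ell^2=\mathrm{Var}\,\Phi . \tag{23}$$

For a walk $\gamma$ from $u$ to $x_\gamma$, put $f_\gamma(\mathcal L)=f(N(\mathcal L)+\gamma;u,x_\gamma)$. Put $d_\gamma=f_\gamma-f_{\gamma^-}$, where $\gamma^-$ omits the last step of $\gamma$; if $\gamma$ has no steps, $f_{\gamma^-}$ means $\bar f$. By Eq. (22),

$$\sum_\gamma\beta^{|\gamma|}\|d_\gamma\|^2\le CS\,\mathcal E(f),\qquad \sum_\gamma\beta^{|\gamma|}\langle d_\gamma^4\rangle\le CS\,\|f\|_4^4 . \tag{24}$$

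Let $\Phi_v=\chi^{-1}\sum_{\gamma:\,x_\gamma=v}\beta^{|\gamma|}f_\gamma$ be the average over walks that end at $v$. Telescoping along each walk gives

$$\Phi_v-\bar f=\chi^{-1}\sum_\gamma\beta^{|\gamma|}\,G(x_\gamma,v)\,d_\gamma .$$

Since $\sum_\gamma\beta^{|\gamma|}G(x_\gamma,v)^2=\chi B$, the Cauchy–Schwarz inequality yields

$$|\Phi_v-\bar f|_\ell^2\le\frac B\chi\sum_\gamma\beta^{|\gamma|}\,|d_\gamma|_\ell^2 . \tag{25}$$

Now let $v$ be the root of $\ell$. If $\gamma$ ends at $v$, adding $\ell$ to the gas gives the same worm state as appending $\ell$ to $\gamma$. Thus $D_\ell f_\gamma=\sum_{j=1}^{|\ell|}d_{\gamma\ell_j}$, where $\ell_j$ consists of the first $j$ steps of $\ell$. It follows that

$$|\Phi_v|_\ell^2\le\frac{|\ell|}\chi\sum_{\gamma:\,x_\gamma=v}\beta^{|\gamma|}\sum_j\|d_{\gamma\ell_j}\|^2 . \tag{26}$$

Multiply Eqs. (25) and (26) by $m(\ell)$ and sum over $\ell$, using Eq. (23). In Eq. (26), the sum over the remaining steps of $\ell$ produces a factor $G$. We obtain

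$$\mathrm{Var}_W\bar f\le\frac2\chi\sum_\gamma\beta^{|\gamma|}\,[B+Y(\gamma)]\,\|d_\gamma\|^2,\qquad Y(\gamma)=\sum_{i=0}^{|\gamma|}G\big(x_\gamma,\gamma(i)\big). \tag{27}$$

Under the probability $\beta^{|\gamma|}/S$ and at fixed $x_\gamma=x$, the reversed walk is a killed random walk with Green function $G$. From any starting site $y$, the expected sum of $G(x,\cdot)$ along this walk is $\sum_vG(y,v)G(x,v)\le B$. Ordering the times in $Y^j$ and using the Markov property gives $\langle Y^j\rangle\le j!\,B^j$. Splitting Eq. (27) at $Y=rB$ and applying Eq. (24), we find

$$\mathrm{Var}_W\bar f\le CnB\,\big[r\,\mathcal E(f)+e^{-cr}\|f\|_4^2\big].$$

Use this in Eq. (14), where now $n\sigma=S$ and $\sigma\le K^2=\chi^2\le nB$. Equation (15) follows with $\Theta$ replaced by $nB$, and with it the upper bound in Eq. (21).

The lower bound is the Li–Sokal argument [3,4]. One step changes $\mathcal N$ by at most one, so $\mathcal E(\mathcal N)\le1/2$. For either way of recording the energy, the first term of Eq. (16) is then at least $\langle f\mathcal N\rangle_\pi^2/\mathcal E(\mathcal N)\ge2\,\mathrm{Var}\,\mathcal N$. By Eq. (22) the open walk is independent of the gas, and so

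$$\mathrm{Var}\,\mathcal N\ge\sum_\ell m(\ell)|\ell|^2=\theta n\,[B-G(u,u)]\ge cnB .$$

The last step uses $G(u,u)\ge1$ and $G(u,y)\ge\beta G(u,u)$ for $y\sim u$. The second term of Eq. (16) is at most $C\chi\le C\sqrt{nB}$ and is negligible. This proves Eq. (21). The same lower bound holds for every tether, so Eq. (19) is optimal up to logarithms within the class of models (1).

In the critical regime $1-2d\beta=L^{-2}$ with $d\ge3$, the Fourier sums show that $G(u,u)$ is bounded and that $B$ is of order $b_d(L)$. Hence $z=0$ for $d\ge4$, while $z=1$ for $d=3$. The latter value equals the ratio $\alpha/\nu$ of the Gaussian specific-heat and correlation-length exponents. The logarithmic fit of Ref. [2] for the 3D Gaussian model, made at $L\le64$, therefore cannot persist at large $L$ when the correlation length is of order $L$.

In conclusion, we have bounded the autocorrelation time of WA by the susceptibility and, with a tether, by the bubble diagram. The tethered scheme is local. It has no power-law critical slowing down for the Ising, *XY* and $|\psi|^4$ models in $d\ge4$, and it has $z\le1$ in $d=3$. For the Gaussian model the original scheme saturates the Li–Sokal bound. We have not proved the small exponents measured for interacting models in two and three dimensions, nor that the tether can be dropped for these models in higher dimensions. The three-state Potts model lies outside the class (1).

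---

[1] R. Masaoka, T. Soejima, and H. Watanabe, arXiv:2502.09908.

[2] N. Prokof'ev and B. Svistunov, Phys. Rev. Lett. **87**, 160601 (2001).

[3] Y. Deng, T. M. Garoni, and A. D. Sokal, Phys. Rev. Lett. **99**, 110601 (2007).

[4] X.-J. Li and A. D. Sokal, Phys. Rev. Lett. **63**, 827 (1989).

[5] A. Collevecchio, T. M. Garoni, T. Hyndman, and D. Tokarev, J. Stat. Phys. **164**, 1082 (2016).

[6] W. Feng, H. Guo, and Y. Zhang, arXiv:2609.26197.

[7] M. Jerrum, A. Sinclair, and E. Vigoda, J. ACM **51**, 671 (2004).

[8] U. Wolff, Nucl. Phys. B **810**, 491 (2009).

[9] R. B. Griffiths, C. A. Hurst, and S. Sherman, J. Math. Phys. **11**, 790 (1970); M. Aizenman, Commun. Math. Phys. **86**, 1 (1982); M. Jerrum and A. Sinclair, SIAM J. Comput. **22**, 1087 (1993).

[10] M. Mihail and P. Winkler, Algorithmica **16**, 402 (1996); C. McQuillan, arXiv:1301.2880, where the property is called windability. For a different switching lemma for real $\psi^4$, see T. S. Gunaratnam, C. Panagiotis, R. Panis, and F. Severo, arXiv:2211.00319.

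[11] X. Chen, E. Vigoda, and X. Yang, arXiv:2608.26599; X. Chen, H. Guo, E. Vigoda, and X. Yang, arXiv:2609.20717.

[12] B. Simon and R. B. Griffiths, Commun. Math. Phys. **33**, 145 (1973); F. Dunlop and C. M. Newman, *ibid.* **44**, 223 (1975).

[13] C. M. Newman, Commun. Math. Phys. **41**, 1 (1975).

[14] M. Röckner and F.-Y. Wang, J. Funct. Anal. **185**, 564 (2001).

[15] J. Fröhlich, B. Simon, and T. Spencer, Commun. Math. Phys. **50**, 79 (1976); A. Messager and S. Miracle-Solé, J. Stat. Phys. **17**, 245 (1977); A. Messager, S. Miracle-Solé, and C. Pfister, Commun. Math. Phys. **58**, 19 (1978); A. D. Sokal, Ann. Inst. H. Poincaré A **37**, 317 (1982).

[16] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[17] T. T. Wu, Phys. Rev. **149**, 380 (1966).

[18] Y. Peres and D. Revelle, Electron. J. Probab. **9**, 825 (2004).

[19] K. Symanzik, in *Local Quantum Theory*, edited by R. Jost (Academic, 1969); Y. Le Jan, *Markov Paths, Loops and Fields* (Springer, 2011).
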